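# Hecke eigenfunctions of higher dimensional cat maps and Berry's Gaussian law

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ be a generic symplectic automorphism of the $2d$-dimensional torus, quantized at Planck constant $\hbar=1/p$. Berry's conjecture predicts that the values of its eigenfunctions behave like independent complex Gaussians. For $d=1$, Kurlberg and Rudnick found a semicircle law instead.

We determine the law for every $d\ge2$, along all primes, for every Hecke eigenfunction of multiplicity one. The amplitudes are distributed like those of the traces of independent Haar random unitary matrices of size $2^d$. Consequently the supremum norm tends to $2^d$, all moments of order below $2^d$ are Gaussian, and Berry's law holds in the limit $d\to\infty$. The proof realizes each eigenfunction as a lisse sheaf on affine space and computes its monodromy from the Hecke–Wigner distribution.

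## Introduction

### Hannay–Berry model

The model of Hannay and Berry [HB] attaches to a matrix $A\in\mathrm{Sp}(2d,\mathbb Z)$ and a prime $p$ a unitary operator $\rho(A)$ on functions on $\mathbb F_p^d$. Here $\rho$ is the Weil representation. The centralizer of $A$ modulo $p$ acts by symmetries. Its joint eigenvectors are the *Hecke eigenfunctions* of Kurlberg and Rudnick [KR1].

### Quantum chaos

There are two basic predictions about chaotic eigenfunctions. The first is macroscopic: their mass should equidistribute. For Hecke eigenfunctions with $d=1$ this was proved in [KR1]. The optimal rate was obtained by Gurevich and Hadani [Gu, GH1], and the corresponding Sato–Tate law was studied by Katz [Ka5]. Kelmer [Ke] treated higher dimensions. The recent higher dimensional results [DJ, Ki, KORS, RW, BS] also concern this scale.

The second prediction, due to Berry [Be], is microscopic: the values of an individual eigenfunction should look like a Gaussian random field. For a quantum map this means independent complex Gaussians.

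### Value distribution of Hecke eigenfunctions

For $d=1$ and primes at which $A$ splits, Kurlberg and Rudnick [KR2], using a theorem of Katz [Ka1], showed that the second prediction fails. Apart from a degenerate eigenspace, the amplitudes follow a semicircle law on $[0,2]$. Boundedness at the remaining primes is due to Kurlberg [Ku] and to Gurevich and Hadani [GH2].

We know of no earlier determination of the law for $d\ge2$. We show that the semicircle, which is the law of $|\operatorname{tr}U|$ on $\mathrm U(2)$, is the first member of a sequence converging to Berry's law.

### Geometric approach

Following [Gu, GH2], we replace an eigenfunction by an $\ell$-adic sheaf. It is lisse of rank $2^d$, and the distribution of its values is governed by its monodromy group.

The link to the macroscopic theory is that the Fourier transform of $|\Psi|^2$ is the Wigner distribution of $\Psi$ restricted to a Lagrangian subspace. That distribution is a product of $d$ sums of the kind estimated in [Gu]. We prove that these factors are independent on the Lagrangian, which gives the fourth moment of $\Psi$. The fourth moment then determines the monodromy group, by the method known as Larsen's alternative [Ka3].

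### Side remarks

**Remark 1: what is not proved.** For fixed $d$ the limit law is compactly supported, so Berry's conjecture in its exact form is false for these eigenfunctions. It is recovered only as $d\to\infty$. We treat prime values of $1/\hbar$ and the position representation. We do not settle the equidistribution of arbitrary eigenvectors of $\rho(A)$.

**Remark 2: speed of convergence.** The trace of a Haar unitary matrix approaches a Gaussian faster than exponentially in the size of the matrix [J]. That size is $2^d$ here.

### Results

1. **Value distribution.** Theorem 2.1 and Corollary 2.2 give the joint law of the amplitudes of any finite set of eigenfunctions and their translates. The moments have an error $O(p^{-1/2})$.
2. **Supremum norm.** Every Hecke eigenfunction of multiplicity one has supremum norm $2^d+o(1)$.
3. **Superpositions.** The Gaussian moments persist for arbitrary linear combinations of $p^{o(1)}$ such eigenfunctions (Corollary 2.3).
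4. **Sheaves.** The eigenfunctions are geometrized for all Hecke tori, split or not (Theorem 2.5), and their joint monodromy is computed (Theorem 2.6).

### Structure of the paper

Section 1 describes the model. Section 2 states the main theorem and proves it in two stages, one linear algebraic and one geometric. The Appendix proves the Geometrization Theorem and the Independence Lemma.

## 1. The Hannay–Berry model

### 1.1 Classical torus

Fix $d\ge2$ and put $r=2^d$. We write vectors of length $2d$ as pairs $(u,v)$, with symplectic form $\omega((u,v),(u',v'))=u\cdot v'-v\cdot u'$. A symplectic matrix is written in $d\times d$ blocks:
$$g=\begin{pmatrix}a&b\\ c&e\end{pmatrix}.$$

**Definition 1.1.** A matrix $A\in\mathrm{Sp}(2d,\mathbb Z)$ is *generic* if:

- **(G1)** the Galois group of its characteristic polynomial is the full group of signed permutations, of order $2^d d!$;
- **(G2)** its upper right block is not a symmetric matrix.

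Condition (G1) holds for 100% of matrices, by the appendix of Anderson and Lemke Oliver to [Ki]. Condition (G2) excludes a proper subvariety. An example is
$$A=\begin{pmatrix}5&1&-6&0\\1&3&-1&-1\\1&0&-1&0\\0&1&0&0\end{pmatrix},$$
with characteristic polynomial $X^4-7X^3+13X^2-7X+1$. We fix a generic $A$ throughout.

### 1.2 Quantization

Let $k$ be a finite field of characteristic $p\ge5$. Let $\psi(t)=\exp(2\pi i\operatorname{Tr}_{k/\mathbb F_p}(t)/p)$, and let $\sigma$ be the Legendre character of $k^*$. Let $\mathcal H_k$ be the space of functions on $k^d$, with $\|f\|^2=|k|^{-d}\sum_x|f(x)|^2$. The Heisenberg operators are
$$\pi(u,v)f(x)=\psi\big(v\cdot x+\tfrac12u\cdot v\big)f(x+u).$$

The Weil representation $\rho_k$ of $\mathrm{Sp}(2d,k)$ satisfies the Egorov identity $\rho_k(g)\pi(\xi)\rho_k(g)^{-1}=\pi(g\xi)$. We need two standard formulas [Ge]. If $b=c=0$, then
$$\rho_k(g)f(x)=\sigma(\det a)f(a^{-1}x).\tag{1.1}$$
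If $\det b\ne0$, then
$$\rho_k(g)f(x)=\gamma_k\,\sigma(\det b)\,|k|^{-d/2}\sum_{y\in k^d}\psi(R_g(x,y))f(y),\tag{1.2}$$
where
$$R_g(x,y)=-\tfrac12x\cdot eb^{-1}x+y\cdot b^{-1}x-\tfrac12y\cdot b^{-1}ay.$$
The constant $\gamma_k$ has modulus one and does not depend on $g$. The quantum system at $\hbar=1/p$ is $\rho(A)$ on $\mathcal H$, where $\rho=\rho_{\mathbb F_p}$ and $\mathcal H=\mathcal H_{\mathbb F_p}$.

### 1.3 Hecke eigenfunctions

For large $p$ the centralizer $\mathbb T$ of $A$ in $\mathrm{Sp}(2d)$ is a maximal torus over $\mathbb F_p$. We have $\mathcal H=\bigoplus_\chi\mathcal H_\chi$, where $\chi$ runs over the characters of $\mathbb T(\mathbb F_p)$.

The multiplicities are known [Ge, Ke]. The torus is a product of restrictions of scalars of one dimensional tori. Accordingly $\mathbb T(\mathbb F_p)=\prod_j T_j$, with $T_j$ cyclic of order $p^{d_j}\pm1$ and $\sum d_j=d$. The dimension of $\mathcal H_\chi$ is a product over $j$. The $j$-th factor is $1$, unless $\chi|_{T_j}$ has order two, in which case it is $0$ or $2$.

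We call $\chi$ *simple* if $\dim\mathcal H_\chi=1$, and then write $\Psi_\chi$ for a unit vector in $\mathcal H_\chi$. These vectors account for all but $O(p^{d-1})$ of the $p^d$ members of a Hecke basis.

## 2. The value distribution theorem

### 2.1 Formulation

Let $(\chi_1,h_1),\dots,(\chi_s,h_s)$ be distinct pairs, each consisting of a simple character and a vector in $\mathbb F_p^d$. Put $\Psi_j(x)=\Psi_{\chi_j}(x+h_j)$. For integers $m_j,n_j\ge0$ define
$$M=\frac1{p^d}\sum_{x\in\mathbb F_p^d}\ \prod_{j=1}^s\Psi_j(x)^{m_j}\,\overline{\Psi_j(x)}^{\,n_j}.$$

**Theorem 2.1 (Value distribution).** *Let $A$ be generic and $r=2^d$. For all sufficiently large primes $p$:*

1. *Every simple $\chi$ satisfies $\max_x|\Psi_\chi(x)|\le r+O(p^{-1/2})$.*
2. *If $m_j\not\equiv n_j\pmod r$ for some $j$, then $M=O(p^{-1/2})$.*
3. *If $m_j=n_j$ for all $j$, then*
$$M=\prod_{j=1}^s\int_{\mathrm U(r)}|\operatorname{tr}U|^{2m_j}\,dU+O(p^{-1/2}).$$

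*The implied constants depend only on $d$ and $\sum_j(m_j+n_j)$.*

**Corollary 2.2 (Limit law).** *Fix $s$, take $x$ uniformly at random, and let $p\to\infty$. The following hold uniformly in the pairs $(\chi_j,h_j)$.*

1. *The vector $(|\Psi_j(x)|)_j$ converges in law to $(|\operatorname{tr}U_j|)_j$, where the $U_j$ are independent and Haar distributed in $\mathrm U(2^d)$.*
2. *$\max_x|\Psi_\chi(x)|\to2^d$.*
3. *The moments with all $m_j,n_j<2^d$ converge to those of independent standard complex Gaussians. Hence the law of $(\Psi_j(x))_j$ tends to the standard Gaussian law on $\mathbb C^s$ when first $p\to\infty$ and then $d\to\infty$.*

*Proof.* The variables in (1) are bounded, so their moments determine the limit. The support of $|\operatorname{tr}U|$ contains $r$, which together with Theorem 2.1(1) gives (2). For (3), use $\int_{\mathrm U(r)}|\operatorname{tr}U|^{2m}dU=m!$ for $m\le r$ [DS]. ∎

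**Corollary 2.3 (Superpositions).** *Let $s\le p^{o(1)}$ and $\Psi=\sum_jc_j\Psi_j$, with $\sum_j|c_j|^2=1$. For $m,n<2^d$, the average of $\Psi^m\overline\Psi^{\,n}$ tends to $m!\,\delta_{mn}$.*

*Proof.* Expand the product and compare each term with the same term for independent Gaussians. The total error is $O\big((\sum|c_j|)^{m+n}p^{-1/2}\big)$, and $\sum|c_j|\le s^{1/2}$. A unit linear combination of independent standard Gaussians is a standard Gaussian. ∎

### 2.2 Preparation stage

**Step 1. General position.** Let $F$ be the splitting field of the characteristic polynomial of $A$. Choose $g\in\mathrm{Sp}(2d,F)$ such that $g^{-1}Ag$ is diagonal. From now on $a,b,c,e$ denote the blocks of this $g$.

**Lemma 2.4.** *The block $b$ is invertible, and $S=-b^{-1}a$ is a symmetric matrix with the following properties.*

- **(P1)** *All principal minors of $S$ are non-zero.*
- **(P2)** *For every non-empty proper subset $I\subset\{1,\dots,d\}$, there are $i\in I$ and $j\notin I$ with $S_{ij}\ne0$.*

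*Proof.* Let $\Lambda=\{(0,v)\}$ and $\Lambda'=g^{-1}\Lambda=\{au+bv=0\}$. For a subset $I$, let $E_I$ be the Lagrangian defined by $u_j=0$ for $j\notin I$ and $v_i=0$ for $i\in I$.

The Lagrangian $\Lambda'$ is transverse to some $E_I$. To see this, let $W$ be its projection to the $u$-space, and choose $J$ such that $W$ maps isomorphically onto the coordinates in $J$. If $(u,v)\in\Lambda'\cap E_{J^c}$, then $u=0$. By isotropy $v$ is orthogonal to $W$. Since $v$ is supported on $J$, it vanishes.

The spaces $gE_I$ are the $2^d$ Lagrangians spanned by eigenvectors of $A$. By (G1) the Galois group permutes them transitively, and it fixes $\Lambda$. So $\Lambda'$ is transverse to every $E_I$. The case $I=\emptyset$ shows that $b$ is invertible. Thus $\Lambda'$ is the graph of $S$, which is therefore symmetric. Transversality to $E_I$ says that the principal minor indexed by $I$ is non-zero.

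Let $P_1,\dots,P_d$ be the spectral projectors of $A+A^{-1}$, and put $P_I=\sum_{i\in I}P_i$. If (P2) fails for $I$, then $\Lambda$ is stable under $P_I$. By (G1) it is stable under all $P_{I'}$ with $|I'|=|I|$. Each $P_i$ is a product of these, so $\Lambda$ is stable under $A+A^{-1}$. But the upper right block of $A+A^{-1}$ is the upper right block of $A$ minus its transpose. This contradicts (G2). ∎

Fix a prime of $F$ above $p$, with residue field $\mathbb F_q$. For large $p$ we can reduce $g$ modulo this prime. The eigenvalues of $A$ remain distinct, and Lemma 2.4 remains true.

**Step 2. The eigenfunctions over extension fields.** Let $k$ be a finite extension of $\mathbb F_q$. Then $\mathbb T(k)$ consists of the matrices $g\operatorname{diag}(t,t^{-1})g^{-1}$ with $t\in(k^*)^d$.

For a simple character $\chi$, let $\chi_k$ be its composition with the norm $\mathbb T(k)\to\mathbb T(\mathbb F_p)$. In the coordinate $t$, write
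$$\chi_{\mathbb F_q}(t)=\prod_i\sigma(t_i)\overline{\theta_i(t_i)}.$$
The norm maps each coordinate subgroup $\mathbb F_q^*$ onto one of the groups $T_j$. Since $\chi|_{T_j}$ does not have order two, every $\theta_i$ is non-trivial. Distinct characters $\chi$ give distinct tuples $\theta=(\theta_i)$.

Extend $\theta_i$ to $k$ by the norm, set $\theta_i(0)=0$, and put $\theta(y)=\prod_i\theta_i(y_i)$. By (1.1), the $\chi_k$-eigenspace in $\mathcal H_k$ is the line spanned by $\rho_k(g)\theta$. By (1.2), this line is spanned by
$$x\longmapsto\psi\big(-\tfrac12x\cdot eb^{-1}x\big)\,\Phi_\theta(b^{-1}x),\tag{2.1}$$
where
$$\Phi_\theta(x)=|k|^{-d/2}\sum_{y\in k^d}\theta(y)\,\psi\big(\tfrac12y\cdot Sy+x\cdot y\big).$$

*Remark.* Condition (G2) is needed. If it fails while (G1) holds, then $S$ is diagonal and $\Phi_\theta$ is a product of $d$ one dimensional sums. The fourth moment then tends to $2^d$ rather than $2$.

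### 2.3 Geometrization

Fix $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. We write $t_{\mathcal V}$ for the trace function of a sheaf $\mathcal V$. The symbols $\mathscr L_\psi$ and $\mathscr L_\theta$ denote Artin–Schreier and Kummer sheaves. We use the following published results.

**(F1) Weights** [D]. Let $X$ be smooth and geometrically connected of dimension $n$ over a finite field. Let $\mathcal V$ be lisse and pure of weight $0$. For each finite extension $k$,
$$\Big||k|^{-n}\sum_{x\in X(k)}t_{\mathcal V}(x)-\operatorname{Tr}(\mathrm{Fr}_k\mid \mathcal V_0)\Big|\le\beta\,|k|^{-1/2}.$$
Here $\mathcal V_0$ is the space of coinvariants of the geometric fundamental group, and $\beta$ is the sum of the compactly supported Betti numbers. The Frobenius eigenvalues on $\mathcal V_0$ have modulus one. So as $k$ grows, the upper limit of the modulus of the average is $\dim\mathcal V_0$.

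**(F2) Orthogonality** [BBD, D]. Two geometrically irreducible pure perverse sheaves are geometrically isomorphic if their trace functions over every finite extension are proportional. Conversely, geometrically isomorphic ones differ by a constant twist.

**(F3) Fourier transform** [KL]. The Fourier transform, also relative to a base, preserves perversity, purity and geometric irreducibility.

**(F4) Newton polyhedra** [AS, F]. Let $f$ be a Laurent polynomial in $d$ variables. Suppose the convex hull $\Delta$ of $0$ and the exponents of $f$ has dimension $d$. Suppose also that, for each face not containing $0$, the part of $f$ supported on that face has no critical point in $\mathbb G_m^d$. Then $H^i_c(\mathbb G_m^d,\mathscr L_\theta\otimes\mathscr L_{\psi(f)})$ vanishes for $i\ne d$, and has dimension $d!\operatorname{Vol}(\Delta)$ for $i=d$.

**(F5) Betti numbers** [Ka2, Theorem 12]. For a polynomial $f$, the sum of the compactly supported Betti numbers of $\mathscr L_\theta\otimes\mathscr L_{\psi(f)}$ on $\mathbb A^m\times\mathbb G_m^n$ is bounded in terms of $m$, $n$ and $\deg f$.

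**Theorem 2.5 (Geometrization Theorem).** *Let $p$ be large and let $\chi$ be simple. There is a lisse Weil sheaf $\mathcal F_\chi$ on $\mathbb A^d$ over $\mathbb F_p$ with the following properties.*

1. *(Function) Its trace function on $\mathbb F_p^d$ is a non-zero vector of $\mathcal H_\chi$.*
2. *(Weight) It has rank $r$, is pure of weight $0$, and is geometrically irreducible.*
3. *(Formula) Over each finite extension of $\mathbb F_q$, its trace function is $(-1)^d$ times the function (2.1).*
4. *(Complexity) For a tensor product of $n$ translates of such sheaves or their duals, the sum of the compactly supported Betti numbers is bounded in terms of $d$ and $n$.*

The proof is in §A.1.

### 2.4 Geometric statement

Let $\mathcal F_j$ be the pull-back of $\mathcal F_{\chi_j}$ under $x\mapsto x+h_j$. The *geometric monodromy group* of a lisse sheaf is the Zariski closure of the image of the geometric fundamental group.

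**Theorem 2.6 (Monodromy Theorem).** *For large $p$, the geometric monodromy group of $\mathcal F_1\oplus\dots\oplus\mathcal F_s$ contains $\mathrm{SL}_r\times\dots\times\mathrm{SL}_r$.*

*Proof of Theorem 2.1, given Theorem 2.6.* Purity gives $|t_{\mathcal F_\chi}|\le r$. By (F1), irreducibility and Property 4, the mean square of $t_{\mathcal F_\chi}$ is $1+O(p^{-1/2})$. So $\Psi_\chi$ equals $t_{\mathcal F_\chi}$ times a constant of modulus $1+O(p^{-1/2})$. This proves (1).

Now apply (F1) to
$$\mathcal V=\bigotimes_j\mathcal F_j^{\otimes m_j}\otimes(\mathcal F_j^\vee)^{\otimes n_j}.$$
If $m_j\not\equiv n_j\pmod r$, then the center of the $j$-th copy of $\mathrm{SL}_r$ acts by a non-trivial character. So $\mathcal V_0=0$, which proves (2).

If $m_j=n_j$ for all $j$, then scalars act trivially. The coinvariants of $\mathrm{SL}_r^s$ and of $\mathrm{GL}_r^s$ therefore coincide, and both equal $\mathcal V_0$. Frobenius acts through $\mathrm{GL}_r^s$, so it acts trivially on $\mathcal V_0$. By character theory $\dim\mathcal V_0$ is the product of integrals in (3). ∎

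### 2.5 Proof of the Monodromy Theorem

**Step 1. The Wigner distribution.** For $u,v\in k$ put
$$w_{\theta_i}(u,v)=\frac1{|k|}\sum_{y\in k}\theta_i(y+\tfrac u2)\,\overline{\theta_i(y-\tfrac u2)}\,\psi(vy).$$
Expanding the square gives
$$|\Phi_\theta(x)|^2=\sum_{u\in k^d}W_\theta(u)\psi(x\cdot u),\qquad W_\theta(u)=\prod_{i=1}^dw_{\theta_i}\big(u_i,(Su)_i\big).\tag{2.2}$$

We have $w_{\theta_i}(0,0)=1-|k|^{-1}$. If exactly one of $u,v$ vanishes, then $w_{\theta_i}(u,v)=-|k|^{-1}$. If $uv\ne0$, the substitution $y=uz$ gives $w_{\theta_i}(u,v)=|k|^{-1/2}\kappa_{\theta_i}(uv)$, where
$$\kappa_{\theta_i}(n)=|k|^{-1/2}\sum_{z\ne\pm1/2}\theta_i\Big(\frac{z+1/2}{z-1/2}\Big)\psi(nz).$$
These are sums of the type that appear in the rate conjecture [Gu]. By Lemma A.1, $-\kappa_{\theta_i}$ is the trace function of a lisse sheaf $\mathcal K_{\theta_i}$ on $\mathbb G_m$, of rank two and weight $0$. In particular
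$$|w_{\theta_i}(u,v)|\le2|k|^{-1/2}\qquad\text{for }(u,v)\ne(0,0).\tag{2.3}$$

Put $Q_i(u)=u_i(Su)_i$, and let $\mathbb U\subset\mathbb A^d$ be the open set where no $Q_i$ vanishes. On $\mathbb U$ define
$$\mathcal G_\theta=\bigotimes_{i=1}^dQ_i^*\mathcal K_{\theta_i}.$$

**Lemma 2.7 (Independence Lemma).** *The sheaf $\mathcal G_\theta$ is geometrically irreducible. If $\mathcal G_\theta$ is geometrically isomorphic to $\mathcal G_{\theta'}\otimes\mathscr L_{\psi(h\cdot u)}$, then $\theta'=\theta$ and $h=0$.*

The proof is in §A.2.

**Step 2. The fourth moment.** Let $h\in\mathbb F_q^d$. We claim that, as $k$ runs through the finite extensions of $\mathbb F_q$,
$$\frac1{|k|^d}\sum_{x\in k^d}|\Phi_\theta(x)|^2\,|\Phi_{\theta'}(x+h)|^2\longrightarrow\begin{cases}2&\text{if }\theta'=\theta\text{ and }h=0,\\1&\text{otherwise.}\end{cases}\tag{2.4}$$
By (2.2) and Plancherel, the left side equals
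$$\sum_{u\in k^d}W_\theta(u)\,\overline{W_{\theta'}(u)}\,\psi(-h\cdot u).$$
Sort the terms by the set $I$ of indices $i$ with $(u_i,(Su)_i)\ne(0,0)$. By (2.3), each term is at most $4^d|k|^{-|I|}$ in modulus.

- If $I$ is empty, then $u=0$, and the term tends to $1$.
- Suppose $I$ is non-empty and proper. Then $u$ is supported on $I$, and $(Su)_j=0$ for $j\notin I$. By (P2) there are at most $|k|^{|I|-1}$ such $u$. They contribute $O(|k|^{-1})$.
- The $u\notin\mathbb U$ with $|I|=d$ number $O(|k|^{d-1})$. They also contribute $O(|k|^{-1})$.
- On $\mathbb U$ we have $W_\theta=(-1)^d|k|^{-d/2}t_{\mathcal G_\theta}$. By (F1) and Lemma 2.7, these terms contribute $1+o(1)$ in the first case of (2.4), and $o(1)$ in the second.

This proves (2.4).

Write $\operatorname{End}\mathcal F_j=\overline{\mathbb Q}_\ell\oplus\operatorname{Ad}\mathcal F_j$, where the second summand consists of the endomorphisms of trace zero. These sheaves are geometrically semisimple. The trace function of $\operatorname{End}\mathcal F_j$ over $k$ is $|\Phi_\theta(b^{-1}x+b^{-1}h_j)|^2$, with $\theta$ attached to $\chi_j$.

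By (F1) and (2.4), the space of geometric maps $\operatorname{End}\mathcal F_i\to\operatorname{End}\mathcal F_j$ has dimension $2$ for $i=j$ and dimension $1$ for $i\ne j$. Hence **the sheaves $\operatorname{Ad}\mathcal F_j$ are geometrically irreducible and pairwise non-isomorphic.**

**Step 3. One sheaf.** Let $G_j\subset\mathrm{PGL}_r$ be the image of the geometric monodromy group of $\mathcal F_j$. Its Lie algebra is a $G_j$-stable subspace of the adjoint representation, which is irreducible by Step 2. So either $G_j=\mathrm{PGL}_r$, or $G_j$ is finite.

Suppose $G_j$ is finite. By Jordan's theorem it has a normal abelian subgroup whose index is bounded in terms of $r$. For $p$ larger than this bound, the quotient has order prime to $p$. Affine space over $\overline{\mathbb F}_p$ has no non-trivial connected Galois étale cover of degree prime to $p$. So $G_j$ is abelian. This is impossible, since it acts irreducibly in dimension $r^2-1>1$. Therefore $G_j=\mathrm{PGL}_r$.

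**Step 4. Several sheaves.** We use the Goursat–Kolchin–Ribet argument [Ka4, §1.8]. Let $G\subset\mathrm{PGL}_r^s$ be the image of the joint geometric monodromy group. It surjects onto each factor.

Since $\mathrm{PGL}_r$ is simple, the projection of $G$ to a pair of factors is either surjective or the graph of an automorphism. A graph would give $\operatorname{Ad}\mathcal F_i\cong\operatorname{Ad}\mathcal F_j$, which Step 2 excludes. So $G$ surjects onto every pair of factors. Since $\mathrm{PGL}_r$ is perfect, Ribet's lemma gives $G=\mathrm{PGL}_r^s$. Taking commutators shows that the monodromy group contains $\mathrm{SL}_r^s$. ∎

## Appendix. Proofs for Section 2

### A.1 Proof of the Geometrization Theorem

**Step 1. Construction over $\mathbb F_q$.** Consider the sheaf $\mathscr L_{\theta(y)}\otimes\mathscr L_{\psi(y\cdot Sy/2)}$ on $\mathbb G_m^d$. Every $\theta_i$ is non-trivial, so its extension by zero to $\mathbb A^d$ is its middle extension. After a shift it is a geometrically irreducible pure perverse sheaf. By (F3), so is its Fourier transform.

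The stalk of the transform at $x$ is computed by (F4), applied to $f(y)=\frac12y\cdot Sy+x\cdot y$. The diagonal entries of $S$ are non-zero. So, for every $x$, the polyhedron $\Delta$ is the simplex with vertices $0$ and twice the standard basis vectors, and $d!\operatorname{Vol}(\Delta)=2^d$.

The faces not containing $0$ carry the quadratic forms of the principal submatrices of $S$. These are non-degenerate by (P1), so (F4) applies at every $x$. The transform is therefore a shift of a single sheaf $\mathcal S_\theta$, all of whose stalks have rank $r$.

Let $\jmath$ be the inclusion of a dense open set on which $\mathcal S_\theta$ is lisse. The lowest cohomology sheaf of a middle extension is the direct image, so $\mathcal S_\theta=\jmath_*\jmath^*\mathcal S_\theta$. Since the rank is constant, all local monodromy is trivial, and $\mathcal S_\theta$ is lisse.

Normalize $\mathcal S_\theta$ to have weight $0$, so that its trace function is $(-1)^d\Phi_\theta$. Pull it back by $x\mapsto b^{-1}x$, and tensor with the Artin–Schreier sheaf of the phase in (2.1). This gives a sheaf $\mathcal F$ over $\mathbb F_q$ with Properties 2 and 3.

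**Step 2. Descent to $\mathbb F_p$.** Let $\mathrm{Fr}$ raise all coordinates to the power $p$. For $k\supset\mathbb F_q$, define an operator $C$ on $\mathcal H_k$ by $Cf=f\circ\mathrm{Fr}$. The characters $\psi$ and $\sigma$ are invariant under $\mathrm{Fr}$. So (1.2) gives
$$\rho_k(B)\,C=C\,\rho_k(\mathrm{Fr}\,B),$$
first when the upper right block of $B$ is invertible, and then for all $B$, because such matrices generate the group.

The map $\mathrm{Fr}$ preserves $\mathbb T(k)$ and $\chi_k$. So $C$ preserves the $\chi_k$-eigenspace, which is the line spanned by $t_{\mathcal F}$. By (F2), $\mathrm{Fr}^*\mathcal F$ is geometrically isomorphic to $\mathcal F$.

Such an isomorphism is a Weil structure over $\mathbb F_p$. By Schur's lemma, its $[\mathbb F_q:\mathbb F_p]$-th iterate is a scalar multiple of the given structure over $\mathbb F_q$. Rescale it so that the scalar is $1$. The resulting sheaf $\mathcal F_\chi$ has Properties 2 and 3.

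**Step 3. Complexity.** The dual of $\mathcal S_\theta$ has the complex conjugate trace function. It is therefore given by the same construction with $\overline\theta$ and $\overline\psi$.

By the Künneth formula, the cohomology of a tensor product as in Property 4 is, up to a shift, that of a sheaf on $\mathbb A^d\times\mathbb G_m^{nd}$. This sheaf is a Kummer sheaf tensored with the Artin–Schreier sheaf of a quadratic polynomial. Now (F5) gives Property 4.

Let $t$ be the trace function of $\mathcal F_\chi$ on $\mathbb F_p^d$. By (F1), $\|t\|^2=1+O(p^{-1/2})$. So $t\ne0$ for large $p$.

**Step 4. The eigenvalue.** Let $\mathbb T^\circ\subset\mathbb T$ be the open set where the upper right block is invertible. Equivalently, it is the set where $B\Lambda$ is transverse to $\Lambda$. It is non-empty. Indeed, for a scalar $\tau$ with $\tau^2\ne1$, the matrix $\operatorname{diag}(\tau I,\tau^{-1}I)$ takes the graph of $S$ to the graph of $\tau^{-2}S$. These graphs are transverse because $\det S\ne0$.

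On $\mathbb T^\circ\times\mathbb A^d$, sheafify the function $(B,x)\mapsto(\rho(B)t)(x)$ by means of (1.2). Explicitly, start with the pull-back of $\mathcal F_\chi$, and perform three operations:

1. Tensor with a lisse sheaf of rank one.
2. Take the Fourier transform relative to $\mathbb T^\circ$.
3. Make an invertible linear change of variables, and tensor with another lisse sheaf of rank one.

By (F3) the result $\mathcal A$ is, up to a shift, a geometrically irreducible pure perverse sheaf over $\mathbb F_p$.

Let $\mathscr L_\chi$ be the character sheaf on $\mathbb T$, whose trace function over $k$ is $\chi_k$. For $k\supset\mathbb F_q$, the trace function of $\mathcal F_\chi$ is a $\chi_k$-eigenvector. So the trace functions of $\mathcal A$ and of $\mathscr L_\chi\boxtimes\mathcal F_\chi$ over $k$ are proportional.

By (F2) these two sheaves are geometrically isomorphic, up to a shift. Their trace functions over $\mathbb F_p$ are then proportional as well. Thus there is a constant $\nu$ with
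$$\rho(B)t=\nu\,\chi(B)\,t\qquad\text{for all }B\in\mathbb T^\circ(\mathbb F_p).$$

The complement of $\mathbb T^\circ$ is a hypersurface of bounded degree in $\mathbb T$, so it has $O(p^{d-1})$ rational points. For large $p$, the set $\mathbb T^\circ(\mathbb F_p)$ therefore contains more than half of $\mathbb T(\mathbb F_p)$. Every element of the group is then a product of two elements of this set. Hence $\rho(B)t=\nu^2\chi(B)t$ for all $B\in\mathbb T(\mathbb F_p)$. Taking $B=1$ gives $\nu^2=1$. This proves Property 1. ∎

### A.2 Proof of the Independence Lemma

**Lemma A.1.** *Let $\eta$ be a non-trivial character of $\mathbb F_q^*$. There is a lisse sheaf $\mathcal K_\eta$ on $\mathbb G_m$, of rank two and weight $0$, with trace function $-\kappa_\eta$. It has the following properties.*

1. *Its local monodromy at $0$ is unipotent and non-trivial.*
2. *Its geometric monodromy group is $\mathrm{SL}_2$.*
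3. *If $\mathcal K_{\eta'}$ is geometrically isomorphic to $\mathcal K_\eta\otimes\mathcal L$, with $\mathcal L$ of rank one, then $\eta'=\eta$.*

*Proof.* Take the Fourier transform of the sheaf $\mathscr L_{\eta((z+1/2)/(z-1/2))}$, extended by zero to $\mathbb A^1$. By (F3) it is an irreducible middle extension, pure of weight $1$ where it is lisse. The Euler characteristic formula gives rank two at $n\ne0$ and rank one at $n=0$. We define $\mathcal K_\eta$ as its restriction to $\mathbb G_m$, normalized to weight $0$.

Before normalization, the exponential sum at $n=0$ equals $-1$ over every extension. So the line of inertia invariants at $0$ has weight $0$, one less than the generic weight. By the weight theorem for local monodromy [D, 1.8.4], this line belongs to a unipotent Jordan block of size two. This proves (1).

The substitution $z\mapsto-z$ shows that $\kappa_\eta$ is real. So $\mathcal K_\eta$ is self-dual, and its determinant has order at most two. This determinant is thus tame, and it is unramified at $0$. A tame rank one sheaf on $\mathbb G_m$ that is unramified at $0$ is geometrically trivial. So the monodromy group is an irreducible algebraic subgroup of $\mathrm{SL}_2$ containing a non-trivial unipotent element. This proves (2).

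In (3), comparing determinants shows that $\mathcal L^{\otimes2}$ is geometrically trivial, so $\mathcal L$ is tame. By (1) it is unramified at $0$, so it is geometrically trivial. Fourier inversion now gives $\eta'=\eta$. ∎

*Proof of Lemma 2.7.* All fundamental groups below are geometric.

**Step 1. The maps $Q_i$ are surjective on fundamental groups.** By (P2), the linear form $(Su)_i$ involves some variable $u_l$ with $l\ne i$. Take the line through a point of $\mathbb U$ in the direction of $u_l$. On this line $Q_i$ is a non-constant affine function. So $Q_i:\mathbb U\to\mathbb G_m$ has a section over a dense open set, and $\pi_1(\mathbb U)\to\pi_1(\mathbb G_m)$ is surjective. In particular $Q_i^*\mathcal K_\eta$ has monodromy group $\mathrm{SL}_2$.

**Step 2. Irreducibility.** The function $Q_i$ vanishes to order one along the hyperplane $u_i=0$. For $j\ne i$, the function $Q_j$ does not vanish identically there, because $S_{jj}\ne0$.

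Let $N_i\subset\pi_1(\mathbb U)$ be the closed normal subgroup generated by inertia along this hyperplane. It acts trivially on $Q_j^*\mathcal K_\eta$ for $j\ne i$, and on $\mathscr L_{\psi(h\cdot u)}$.

On $Q_i^*\mathcal K_\eta$, the Zariski closure of the image of $N_i$ is a normal subgroup of $\mathrm{SL}_2$. It contains a non-trivial unipotent element, by Lemma A.1(1). So it is all of $\mathrm{SL}_2$. Hence the monodromy group of $\bigoplus_iQ_i^*\m K_{\theta_i}$ is $\mathrm{SL}_2^d$, and $\mathcal G_\theta$ is irreducible.

**Step 3. Non-isomorphism.** Suppose $\mathcal G_\theta\cong\mathcal G_{\theta'}\otimes\mathscr L_{\psi(h\cdot u)}$. As representations of $N_i$, the two sides are multiples of the irreducible representations $Q_i^*\mathcal K_{\theta_i}$ and $Q_i^*\mathcal K_{\theta'_i}$. So the $N_i$-equivariant maps between these two form a line.

Since $N_i$ is normal, this line is stable under $\pi_1(\mathbb U)$. By Step 1 it comes from a rank one subsheaf $\mathcal L\subset\operatorname{Hom}(\mathcal K_{\theta_i},\mathcal K_{\theta'_i})$ on $\mathbb G_m$. This gives $\mathcal K_{\theta_i}\otimes\mathcal L\cong\mathcal K_{\theta'_i}$. By Lemma A.1(3), $\theta_i=\theta'_i$ for every $i$.

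Finally, taking determinants shows that $\mathscr L_{\psi(2^dh\cdot u)}$ is geometrically trivial. Since $p$ is odd, $h=0$. ∎
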